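\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{eg}[lem]{Example}
\newtheorem{remk}[lem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dive}{div}

\title[Spectral fluctuations of translation surfaces]{Green's formula and spectral fluctuations for translation surfaces and pseudo-integrable billiards}
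\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use Green's formula at the conical points to split the spectrum of a translation surface according to the direction of the momentum, and we bound its fluctuations down to the mean level spacing. For almost every horizontal stretch of any translation surface, or of any polygon with horizontal and vertical sides, the variance of the number of eigenvalues in a window of length $L$ at height $\La$ is at most $L$ times a power of $\log\La$, for all $1\le L\le\sqrt\La$. The remainder in Weyl's law is $O(\la^{1/4+\varepsilon})$ in quadratic mean. Up to the logarithms, both bounds are attained by flat tori.
\end{abstract}

\maketitle

\section{Introduction}

Weyl's law gives the mean density of the eigenvalues of a surface, and a basic problem is to find how far the eigenvalues depart from it. The usual measure is the \emph{number variance}, the mean square fluctuation of the number of eigenvalues in a window of length $L$ that moves through $[\La,2\La]$. Translation surfaces of genus at least two, and the polygons that unfold to them, are among the simplest shapes whose eigenvalues cannot be written down. Richens and Berry \cite{RB} called such systems pseudo-integrable. Numerical experiments and periodic orbit heuristics predict that their number variance grows linearly in $L$ until $L$ reaches $\sqrt\La$, where it saturates \cite{Be,BGS1,BGS2}.

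For flat tori these are questions about lattice points, and much is known. The Weyl remainder has size $\la^{1/4}$ in quadratic mean \cite{Cr,Bl,Ke}. The pair correlation is Poissonian for almost every torus \cite{Sa} and under explicit Diophantine conditions \cite{EMM}. Integrable polygons can also be treated by lattice sums; see \cite{CMS} for recent results.

In higher genus there is no lattice. The wave trace at bounded times \cite{Hi} resolves windows of length about $\sqrt\La$. A window of bounded length would require geodesics of length $\sqrt\La$, along which waves are diffracted many times. There are high energy results on eigenfunctions \cite{MR,HM} and on quasimodes \cite{FU}, but we know of no published bound of the predicted size for the number variance.

Our starting point is the paper \cite{HK} of Hillairet and Kokotov. There the effect of the conical points on the Laplacian is encoded in a Green form on a finite-dimensional space, which leads to the $S$-matrix and to a comparison of self-adjoint extensions. On a translation surface this form can also be applied to the \emph{derivatives} of eigenfunctions. It then says that energy and direction commute up to finite rank. We show that this fact can replace the lattice.

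Let $Y$ be a compact translation or half-translation surface, or a \emph{rectilinear polygon}, that is, a polygon with horizontal and vertical sides (holes and slits are allowed). Let $Y_s$ be obtained from $Y$ by multiplying horizontal lengths by $s^{-1/2}$. Let $\la_j(s)$ be the eigenvalues of the Friedrichs Laplacian of $Y_s$, with the Dirichlet or the Neumann condition in the case of a polygon. Set
\[
N_s(\la)=\#\{j:\la_j(s)\le\la\},\qquad
W_s(\la)=\frac{|Y_s|}{4\pi}\,\la\mp\frac{|\partial Y_s|}{4\pi}\sqrt\la ,
\]
with the minus sign for the Dirichlet condition. The quantities to be estimated are
\begin{align*}
\Sigma_s^2(\La,L)&=\frac1\La\int_\La^{2\La}\Big|N_s(\la+L)-N_s(\la)-\frac{|Y_s|}{4\pi}L\Big|^2d\la,\\
\Theta_s^2(\La)&=\frac1\La\int_\La^{2\La}\big|N_s(\la)-W_s(\la)\big|^2d\la .
\end{align*}

\begin{theorem}\label{main}
For every such $Y$ there is a constant $C$ such that, for all $\La\ge2$ and $1\le L\le\sqrt\La$,
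\begin{equation}\label{avg}
\int_1^2\Sigma_s^2(\La,L)\,ds\le CL\log^6\La,\qquad
\int_1^2\Theta_s^2(\La)\,ds\le C\sqrt\La\,\log^6\La .
\end{equation}
For almost every $s>0$ there is a constant $C_s$ such that, for all $\La\ge2$ and $1\le L\le\sqrt\La$,
\begin{equation}\label{ae}
\Sigma_s^2(\La,L)\le C_sL\log^9\La,\qquad \Theta_s^2(\La)\le C_s\sqrt\La\,\log^9\La .
\end{equation}
\end{theorem}

Up to scaling, the family $Y_s$ is a Teichm\"uller geodesic. Hence \eqref{ae} holds for almost every surface with respect to any measure invariant under the Teichm\"uller flow, and in particular for almost every surface in every stratum.

\begin{corollary}\label{cor}
For almost every $s>0$ the following hold.
\begin{enumerate}
\item $|N_s(\la)-W_s(\la)|\le\la^{1/4}\log^5\la$ for all $\la$ outside a set of density zero.
\item There are $O(\La\log^9\La)$ pairs $(i,j)$ with $\la_i(s),\la_j(s)\le\La$ and $|\la_i(s)-\la_j(s)|\le1$.
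\item For large $\La$, at least $c_s\La/\log^9\La$ of the intervals $[n,n+1)$ with $0\le n\le\La$ contain an eigenvalue, where $c_s>0$.
\end{enumerate}
\end{corollary}

The exponent $1/4$ is the one in Hardy's conjecture for the circle problem. By \cite{Bl,EMM}, rectangular tori attain both bounds in \eqref{avg} apart from the logarithms. The theorem is therefore the upper half of the predicted behavior, up to logarithms, in the whole range of $L$. We do not prove the matching lower bound in higher genus, nor the existence of a limiting pair correlation.

In the proof we compress the Laplacian to sectors of directions. Cutting a sector in two changes its counting function by only $O(\log^2\La)$. When the surface is stretched, the eigenvalues of different sectors move at different speeds. So they seldom meet, and their fluctuations are almost orthogonal.

Several ingredients have a history. Our direction operator is close to the one that Forni \cite{Fo} builds from the Cauchy--Riemann operators. Low rank approximation for matrices with a commutator of low rank is a standard tool of numerical analysis \cite{BT}, and so is the hierarchical block structure \cite{Hac}. The count of close pairs adapts C\'ordoba's argument for crossing tubes \cite{Co} and the bilinear Whitney decomposition of \cite{TVV}. Averaging over shapes goes back to Kendall \cite{Ke} and Sarnak \cite{Sa}, and Hassell \cite{Has} used a stretching parameter to control the clustering of billiard eigenvalues.

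\subsection*{Organization of the paper}
Section \ref{s2} reduces the three kinds of shapes to translation surfaces and recalls the smoothed Weyl law. In Section \ref{s3} we introduce the direction operator and the sectors. In Section \ref{s4} we count close pairs of eigenvalues in a sector. In Section \ref{s5} we prove that the sectors are almost orthogonal and deduce the theorem.

\section{Translation surfaces and rectilinear polygons}\label{s2}

\subsection{Unfolding}
In each case $Y=X/G$, where $X$ is a compact translation surface and $G$ is a group of at most four isometries whose differentials have the form $\mathrm{diag}(\pm1,\pm1)$. For a half-translation surface, $X$ is the holonomy cover. For a polygon, $X$ is glued from four reflected copies of $Y$. Functions on $Y$ are identified with functions on $X$ that transform by a fixed character of $G$. The character is trivial, except for the Dirichlet condition, where it equals $-1$ on both reflections. On these functions the $\la_j(s)$ are the min-max values of
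\begin{equation}\label{ray}
\frac{s\|\partial_xu\|^2+\|\partial_yu\|^2}{\|u\|^2},\qquad u\in H^1(X).
\end{equation}
We will use the rough Weyl bound $N_s(\la)\le C(1+\la)$, which is uniform for $s\in[\frac12,3]$.

\begin{eg}
An L-shaped table unfolds to a surface of genus two with one conical point, of angle $6\pi$. A rectangle with a slit issuing perpendicularly from one side, known as the barrier billiard, unfolds to a surface of genus two with two conical points of angle $4\pi$.
\end{eg}

\noindent\emph{Notation.} We denote by $P$ the set of conical points of $X$. Implied constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $Y$ and on the fixed test functions that occur.

\subsection{The smoothed counting function}
The following fact is standard.

\begin{lem}\label{weyl}
There is a real even Schwartz function $\varphi$ of integral $1$ such that, with $\Phi(x)=\int_{-\infty}^x\varphi$,
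\[
\sum_j\Phi\big(k-\sqrt{\la_j(s)}\big)=W_s(k^2)+O(1)\qquad(k\ge1,\ 1\le s\le2).
\]
\end{lem}

\begin{proof}
Let $g$ be an even Schwartz function whose Fourier transform is supported in a sufficiently small interval, which can be chosen independently of $s$. By finite propagation speed \cite{CT}, the kernel of $g(\sqrt\Delta)$ on the diagonal agrees locally with that of the plane, a half-plane, an infinite cone or an infinite wedge. The plane and the half-plane give the first two terms of
\[
\sum_jg(\sqrt{\la_j})=\frac{|Y_s|}{2\pi}\int_0^\infty g(r)\,r\,dr\mp\frac{|\partial Y_s|}{4\pi}\int_0^\infty g(r)\,dr+c_Y\,g(0).
\]
What remains at a vertex is invariant under dilations of $g$. As a functional of $\hat g$ it is an even distribution homogeneous of degree zero, hence a constant. This gives the last term. It depends only on the angles, which do not change with $s$.

Choose $\varphi$ with $\hat\varphi$ supported in the same interval, and take $g(r)=\Phi(k-r)-\Phi(-k-r)$. The two integrals are $k^2/2+O(1)$ and $k$, while $\sum_j\Phi(-k-\sqrt{\la_j})=O(1)$.
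\end{proof}

\section{The Friedrichs Laplacian and the direction operator}\label{s3}

\subsection{A commutator of finite rank}
Let $\cH$ be the space of functions in $H^1(X)$ that have mean zero and transform by our character. We give it the scalar product $\langle u,v\rangle_\cH=\int\nabla u\cdot\nabla\bar v$. Define self-adjoint operators $M$ and $B$ on $\cH$ by
\[
\langle Mu,v\rangle_\cH=\int_Xu\bar v,\qquad \langle Bu,v\rangle_\cH=\int_X\partial_xu\,\partial_x\bar v .
\]
The operator $M$ is the inverse of the Friedrichs Laplacian, and it is Hilbert--Schmidt. We call $B$ the \emph{direction operator}. It satisfies $0\le B\le1$, and it quantizes $\cos^2\theta$, where $\theta$ is the direction of the momentum.

Put $\beta_s(a)=1+(s-1)a$. By \eqref{ray}, the inverses of the nonzero $\la_j(s)$ are the eigenvalues of
\begin{equation}\label{pencil}
\beta_s(B)^{-1/2}M\,\beta_s(B)^{-1/2}.
\end{equation}
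The operators $M$ and $B$ do not depend on $s$.

\begin{prop}\label{rank}
The commutator $[M,B]$ has finite rank.
\end{prop}

\begin{proof}
Let $\Delta$ be the closure of the Laplacian on $C_0^\infty(X\setminus P)$. As explained in \cite[Section 3]{HK}, the Green form
\[
\mathcal G(f,g)=\langle\Delta^*f,g\rangle_{L^2}-\langle f,\Delta^*g\rangle_{L^2}
\]
is defined on the quotient $\dom(\Delta^*)/\dom(\Delta)$, which has finite dimension $r$.

Let $u_j\in\cH$ be $L^2$-orthonormal eigenfunctions for $s=1$, and let $w_j=\partial_xu_j$. Then $w_j\in L^2(X)$, and $w_j$ solves the same eigenvalue equation as $u_j$ on $X\setminus P$. So $w_j\in\dom(\Delta^*)$ and
\[
(\la_i-\la_j)\langle w_i,w_j\rangle_{L^2}=\mathcal G(w_i,w_j).
\]
In the orthonormal basis $e_j=u_j/\sqrt{\la_j}$ of $\cH$ this reads
\[
\langle[M,B]e_i,e_j\rangle_\cH=(\la_i\la_j)^{-3/2}\,\mathcal G(w_i,w_j).
\]
Every finite submatrix therefore has rank at most $r$, and so has the operator.
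\end{proof}

\subsection{Sectors}
From now on $\ka=2^{m_0}$ is a large power of two. We study the eigenvalues with $\sqrt{\la_j}\asymp\ka$.

Fix $h\in[0,2/\ka)$, to be chosen in the next lemma. For $0\le m\le m_0$, divide $I_0=[-h,2-h)$ into $2^m$ half-open intervals of equal length. Let $\cI_m$ be the set of those that meet $[0,1]$. These intervals form a tree, and we call the elements of $\cI_{m_0}$ its \emph{leaves}. A leaf has length $2/\ka$. For each interval $I$ we fix a point $a_I\in I\cap[0,1]$ and put $\Pi_I=\one_I(B)$. The two halves of $I$ are denoted by $I'$ and $I''$. A half that misses $[0,1]$ has $\Pi=0$ and is ignored.

\begin{lem}\label{cut}
There are $h$ and $R\asymp\log^2\ka$ such that, for every endpoint $c$ of a leaf,
\[
\one_{(-\infty,c)}(B)\,M\,\one_{[c,\infty)}(B)=Z_c+O(\ka^{-14}),\qquad \operatorname{rank}Z_c\le R,
\]
where the error is measured in operator norm.
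\end{lem}

\begin{proof}
Let $\epsilon=\ka^{-30}$. A given point belongs to $\bigcup_c[c-\epsilon,c)$ for a proportion at most $\epsilon\ka/2$ of the values of $h$. So we can choose $h$ such that
\[
\sum_c\|\one_{[c-\epsilon,c)}(B)M\|_{HS}^2\le\tfrac12\epsilon\ka\|M\|_{HS}^2 .
\]
The contribution of $[c-\epsilon,c)$ is then $O(\ka^{-14})$.

Cover $[0,c-\epsilon)$ by $O(\log\ka)$ disjoint intervals $J=[c-4\rho,c-2\rho)$, with $\rho=2^{l-1}\epsilon$ and $l\ge0$. For one of them put $A=\one_J(B)M\one_{[c,\infty)}(B)$. Let $B_1$ and $B_2$ be the restrictions of $B-c+3\rho$ to the ranges of $\one_J(B)$ and $\one_{[c,\infty)}(B)$. Then $\|B_1\|\le\rho$ and $\|B_2^{-1}\|\le1/(3\rho)$.

By Proposition \ref{rank}, $B_1A-AB_2$ has rank at most $r$, and so has $A-B_1AB_2^{-1}$. Iterating, $A-B_1^nAB_2^{-n}$ has rank at most $rn$, while $\|B_1^nAB_2^{-n}\|\le3^{-n}\|M\|$. Take $n\asymp\log\ka$ with $3^{-n}\le\ka^{-15}$ and sum over $J$.
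\end{proof}

We now absorb the small errors into the operator. For each interval $I$ that is split at a point $c$, with left half $I'$, replace the block $\Pi_{I'}M\Pi_{I''}$ of $M$ by $\Pi_{I'}Z_c\Pi_{I''}$, and replace the adjoint block accordingly. These blocks are pairwise disjoint, and there are at most $\ka$ intervals to treat. We obtain a compact self-adjoint operator $M'$ with
\[
\|M'-M\|\lesssim\ka^{-13},\qquad \Pi_IM'\Pi_I=\Pi_IM\Pi_I\quad\text{for every leaf }I.
\]

\begin{defn}
For $s\in[\frac12,3]$, the operator of the sector $I$ is
\[
T_I(s)=\beta_s(B)^{-1/2}\,\Pi_IM'\Pi_I\,\beta_s(B)^{-1/2}\qquad\text{on }\ran\Pi_I .
\]
We write its positive eigenvalues, in decreasing order, as $k_{I,j}(s)^{-2}$. We call the numbers $k_{I,j}(s)$ the \emph{frequencies} of $I$.
\end{defn}

\subsection{Motion of the frequencies}
Put $v_s(a)=a/(2\beta_s(a))$. For $a\in[0,1]$ and $s\in[\frac12,3]$ we have $\partial_av_s(a)=1/(2\beta_s(a)^2)\asymp1$.

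\begin{lem}\label{basic}
\begin{enumerate}
\item[(a)] In the range of frequencies $\asymp\ka$, the frequencies of $I_0$ and the nonzero numbers $\sqrt{\la_j(s)}$ agree, in order, up to $O(\ka^{-10})$.
\item[(b)] The operator $T_I(s)-T_{I'}(s)\oplus T_{I''}(s)$ has rank at most $2R$. Hence in any bounded interval the number of frequencies of $I$ differs by at most $4R$ from the sum of those of $I'$ and $I''$.
\item[(c)] The function $\log k_{I,j}(s)$ is Lipschitz, and its derivative lies almost everywhere in $v_s(\bar I\cap[0,1])$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{pencil} and the bound on $M'-M$. Part (b) follows from the construction of $M'$ and the min-max principle.

For (c), the numbers $k_{I,j}(s)^{-2}$ are the positive max-min values of $\langle M'u,u\rangle/\langle\beta_s(B)u,u\rangle$ on $\ran\Pi_I$. For a unit vector $u$ in that space, $\langle\beta_s(B)u,u\rangle=\beta_s(b)$ with $b=\langle Bu,u\rangle\in\bar I\cap[0,1]$. So $k_{I,j}(s')^2/k_{I,j}(s)^2$ lies between the extreme values of $\beta_{s'}(b)/\beta_s(b)$ for such $b$. Let $s'\to s$.
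\end{proof}

\section{Close pairs of frequencies}\label{s4}

\subsection{The smallest sectors}
A leaf should have about one frequency in each unit interval, and more if it is near an end of $[0,1]$. We prove this up to logarithms. Put
\[
w(a)=\big((a+\ka^{-1})(1-a+\ka^{-1})\big)^{-1/2}.
\]
For a leaf $I$ let $d_I=\log^2\ka+w(a_I)\log\ka$. For any other interval $I$ of the tree, let $d_I$ be the sum of $d_J$ over the leaves $J\subset I$.

The sum of $w(a_I)^2$ over the leaves is $O(\ka\log\ka)$. By the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{dI}
\sum_{I\in\cI_m}d_I^2\lesssim2^{-m}\ka^2\log^4\ka\qquad(0\le m\le m_0).
\end{equation}

\begin{prop}\label{leaf}
Let $I$ be an interval of the tree and let $t\ge1$. Any interval of length $t$ contains at most $O(t\,d_I)$ of the frequencies $k_{I,j}(1)$ that lie in $[\ka/16,16\ka]$.
\end{prop}

\begin{proof}
By Lemma \ref{basic}(b), and since $R\lesssim d_J$ for every leaf $J$, it suffices to treat a leaf $I$ and an interval $[k,k+1]$ with $k\asymp\ka$. Write $a=a_I$. Let $\cV_0$ be spanned by the eigenvectors of $T_I(1)=\Pi_IM\Pi_I$ with frequency in $[k,k+1]$.

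\emph{Step 1: two approximate equations.}
Lemma \ref{cut}, applied at both ends of $I$, shows that $(1-\Pi_I)M\Pi_I$ is within $O(\ka^{-14})$ of an operator of rank at most $2R$. So on a subspace $\cV\subset\cV_0$ of codimension at most $2R$,
\[
\|(M-k^{-2})u\|_\cH\lesssim\ka^{-3}\|u\|_\cH,\qquad \|(B-a)u\|_\cH\le2\ka^{-1}\|u\|_\cH .
\]
In the rest of the proof, unlabelled norms are $L^2$ norms. Pairing the first inequality with $u$ gives $\|\nabla u\|\asymp\ka\|u\|$.

We may pair both inequalities with any $f\in H^1(X)$, because projecting $f$ to $\cH$ changes none of the integrals. Combining the results,
\begin{align*}
\Big|\int\partial_xu\,\partial_x\bar f-ak^2\int u\bar f\Big|&\lesssim\|u\|\,\|\nabla f\|,\\
\Big|\int\partial_yu\,\partial_y\bar f-(1-a)k^2\int u\bar f\Big|&\lesssim\|u\|\,\|\nabla f\|.
\end{align*}
By the Riesz representation theorem there are vector fields $F_1,F_2$ with $\|F_i\|\lesssim\|u\|$ such that, on $X\setminus P$,
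\begin{equation}\label{two}
(-\partial_x^2-ak^2)u=\dive F_1,\qquad(-\partial_y^2-(1-a)k^2)u=\dive F_2 .
\end{equation}

\emph{Step 2: localization.}
Consider the discs of radius $\epsilon/\ka$ about the conical points. Let $\cV'\subset\cV$ consist of the functions with mean zero on each of them. Its codimension in $\cV$ is at most $\#P$. By Poincar\'e's inequality we can fix $\epsilon>0$, independently of $\ka$, so that these discs carry at most a quarter of $\|u\|^2$ for $u\in\cV'$.

Cover the rest of $X$ by $O(\log\ka)$ embedded Euclidean discs $U_\nu$ with bounded overlap. Their radii $\rho_\nu$ are taken comparable to their distance from $P$, or to $1$ if $P$ is empty. Thus $\ka^{-1}\lesssim\rho_\nu\lesssim1$. Choose $\chi_\nu\in C_0^\infty(U_\nu)$ with $|\partial^n\chi_\nu|\lesssim\rho_\nu^{-n}$ and $\sum\chi_\nu^2\ge1$ outside the small discs.

Regard $\chi_\nu u$ as a function on $\R^2$. Let $\hat u_\nu(\zeta)$, $\zeta=(\xi,\eta)$, be its unitary Fourier transform, and put
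\[
p(\zeta)=\max\big(|\xi^2-ak^2|,\ |\eta^2-(1-a)k^2|\big).
\]
By \eqref{two},
\[
(-\partial_x^2-ak^2)(\chi_\nu u)=\dive(\chi_\nu F_1)-\nabla\chi_\nu\cdot F_1-2\,\partial_x\chi_\nu\,\partial_xu-u\,\partial_x^2\chi_\nu ,
\]
and similarly in $y$. It follows that
\begin{equation}\label{fourier}
\int\frac{p(\zeta)^2}{\ka^2+|\zeta|^2}\,|\hat u_\nu|^2d\zeta\lesssim\frac{e_\nu^2}{\rho_\nu^2},
\end{equation}
where
\[
e_\nu^2=\int_{U_\nu}\big(|F_1|^2+|F_2|^2+|u|^2+\ka^{-2}|\nabla u|^2\big),\qquad \sum_\nu e_\nu^2\lesssim\|u\|^2.
\]

\emph{Step 3: counting.}
For $A\ge1$ let $Q_\nu=\{\zeta:p(\zeta)\le A\ka/\rho_\nu\}$. Since $|\zeta|^2\le k^2+2p(\zeta)$, outside $Q_\nu$ we have
\[
\frac{p^2}{\ka^2+|\zeta|^2}\gtrsim\min\Big(\frac{p^2}{\ka^2},\,p\Big)\gtrsim\frac A{\rho_\nu^2}.
\]
By \eqref{fourier}, the mass of $\hat u_\nu$ outside $Q_\nu$ is $O(e_\nu^2/A)$. Fixing $A$ large enough, we get
\[
\|u\|^2\le2\sum_\nu\int_{Q_\nu}|\hat u_\nu|^2\qquad(u\in\cV').
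\]
Sum this over an $L^2$-orthonormal basis of $\cV'$. Bessel's inequality, applied at each $\zeta$, gives $\dim\cV'\lesssim\sum_\nu\rho_\nu^2\,|Q_\nu|$.

For $b\ge0$ and $\tau>0$, the set $\{\xi:|\xi^2-b|\le\tau\}$ has measure $O(\tau/\sqrt{b+\tau})$. With $\tau=A\ka/\rho_\nu\gtrsim\ka$ this yields $\rho_\nu^2|Q_\nu|\lesssim w(a)$. Hence
\[
\dim\cV_0\lesssim R+\#P+w(a)\log\ka\lesssim d_I.\qedhere
\]
\end{proof}

\subsection{Separated sectors}
Let $\cK=[\ka/8,8\ka]$ and $\ell_m=2^m/\ka$. Thus $\ell_0$ is the order of the mean spacing of the numbers $\sqrt{\la_j}$, and $\ell_{m_0}=1$. For $0<\ell\le1$ define
\begin{align*}
n_I(s,k;\ell)&=\#\{j:k_{I,j}(s)\in\cK\cap[k,k+\ell)\},\\
\cP_\ell(I,J)&=\frac1\ell\int_{1/2}^3\int_\R n_I(s,k;\ell)\,n_J(s,k;\ell)\,dk\,ds .
\end{align*}
Equivalently,
\begin{equation}\label{fejer}
\cP_\ell(I,J)=\int_{1/2}^3\ \sum_{k_{I,i},\,k_{J,j}\in\cK}\Big(1-\frac{|k_{I,i}(s)-k_{J,j}(s)|}{\ell}\Big)_+ds .
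\end{equation}
In particular $\cP_\ell$ is nondecreasing in $\ell$.

\begin{lem}\label{cross}
Let $I,J\in\cI_m$ be separated by one or two intervals of the same level. Then $\cP_{\ell_m}(I,J)\lesssim2^md_Id_J$.
\end{lem}

\begin{proof}
By Lemma \ref{basic}(c), the function
\[
\delta_{ij}(s)=\log k_{I,i}(s)-\log k_{J,j}(s)
\]
is monotone, and $|\delta_{ij}'|\asymp2^{-m}$. The pair $(i,j)$ contributes to \eqref{fejer} only while $|\delta_{ij}(s)|\lesssim\ell_m/\ka$. This happens on a set of $s$ of measure $O(2^m\ell_m/\ka)$.

If the pair contributes at all, then $|\delta_{ij}(1)|\lesssim2^{-m}+\ell_m/\ka\lesssim2^{-m}$, and both frequencies lie in $[\ka/16,16\ka]$ at $s=1$. By Proposition \ref{leaf} there are $O(\ka d_I)$ choices of $i$. For each of them there are $O(2^{-m}\ka\,d_J)$ choices of $j$. The product of the three bounds is $O(\ka\ell_md_Id_J)$.
\end{proof}

\subsection{Induction over the tree}

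\begin{prop}\label{pairs}
For $0\le m\le m_0$,
\[
\sum_{I\in\cI_m}\int_{1/2}^3\int_\R n_I(s,k;\ell_m)^2\,dk\,ds\lesssim2^m\ka\log^5\ka .
\]
\end{prop}

\begin{proof}
Let $S_m$ be the sum of $\cP_{\ell_m}(I,J)$ over the ordered pairs of equal or adjacent intervals in $\cI_m$. The left-hand side of the claim is at most $\ell_mS_m$. So it suffices to show that $S_m\lesssim\ka^2\log^5\ka$.

For a leaf $I$, Lemma \ref{basic}(c) gives
\[
k_{I,j}(s)=\beta_s(a_I)^{1/2}\,k_{I,j}(1)\,\big(1+O(\ka^{-1})\big).
\]
By Proposition \ref{leaf} we then have $n_I(s,k;1)\lesssim d_I$ for all $s$ and $k$. Hence $\cP_1(I,J)\lesssim\ka d_Id_J$, and \eqref{dI} gives $S_{m_0}\lesssim\ka^2\log^4\ka$.

Now let $m<m_0$ and $\ell=\ell_{m+1}$. By monotonicity, $S_m$ can only increase when $\ell_m$ is replaced by $\ell$. By Lemma \ref{basic}(b),
\[
n_I(s,k;\ell)\le n_{I'}(s,k;\ell)+n_{I''}(s,k;\ell)+4R\,\one_{[0,8\ka]}(k).
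\]
Insert this bound, and the same one for $J$, into $\cP_\ell(I,J)$. Then sum over the $O(2^m)$ pairs. There are four kinds of terms.
\begin{itemize}
\item The pairs of halves that are equal or adjacent contribute at most $S_{m+1}$.
\item The other pairs of halves are separated by one or two intervals. By Lemma \ref{cross} and \eqref{dI} they contribute $O(\ka^2\log^4\ka)$.
\item The terms linear in $R$ involve $\ell^{-1}\int n_{I'}\,dk$, which is the number of frequencies of $I'$ in $\cK$. By Lemma \ref{basic}(a),(b), the sum of these numbers over $\cI_{m+1}$ is $O(\ka^2+2^mR)=O(\ka^2)$. These terms contribute $O(R\ka^2)$.
\item The terms quadratic in $R$ contribute $O(2^mR^2\ka/\ell)=O(R^2\ka^2)$.
\end{itemize}
Thus $S_m\le S_{m+1}+O(\ka^2\log^4\ka)$. There are $m_0\asymp\log\ka$ levels, and the claim follows.
\end{proof}

We will use this result in a smoothed form. For $I\in\cI_m$ put
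\[
n_I^*(s,k)=\sum_{k_{I,j}(s)\in\cK}\Big(1+\frac{|k-k_{I,j}(s)|}{\ell_m}\Big)^{-2}.
\]
Then $n_I^*(s,k)\lesssim\sum_{p\in\mathbb Z}(1+|p|)^{-2}\,n_I(s,k+p\ell_m;\ell_m)$, so Minkowski's inequality gives
\begin{equation}\label{nstar}
\sum_{I\in\cI_m}\int_{1/2}^3\int_\R n_I^*(s,k)^2\,dk\,ds\lesssim2^m\ka\log^5\ka .
\end{equation}

\section{Orthogonality of the sectors and the number variance}\label{s5}

Let $\Omega=[1,2]\times[\ka,3\ka]$ and $\Omega'=[\frac12,3]\times[\ka/2,4\ka]$, with coordinates $(s,k)$. The theorem will follow from the next estimate.

\begin{prop}\label{key}
Let $\psi$ be a real Schwartz function of integral zero. For $0\le m\le m_0$,
\[
\iint_\Omega\Big|\sum_j\psi\Big(\frac{k-\sqrt{\la_j(s)}}{\ell_m}\Big)\Big|^2dk\,ds\lesssim2^m\ka\log^6\ka .
\]
\end{prop}

The sum contains about $2^m$ significant terms, so this is square root cancellation. In the next two subsections we fix $m$ and write $\ell=\ell_m$.

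\subsection{Transport of a sector}
Fix $\chi\in C_0^\infty((\frac18,8))$ equal to $1$ on $[\frac12,4]$. For a real Schwartz function $f$ and an interval $I$ of the tree, set
\[
F_I^f(s,k)=\sum_j\chi\Big(\frac{k_{I,j}(s)}\ka\Big)f\Big(\frac{k-k_{I,j}(s)}\ell\Big).
\]
If $I$ is not a leaf, set also $E_I^f=F_I^f-F_{I'}^f-F_{I''}^f$. Then
\begin{equation}\label{tele}
F_{I_0}^f=\sum_{I\in\cI_m}F_I^f+\sum_{n<m}\ \sum_{I\in\cI_n}E_I^f .
\end{equation}
Each term is nearly constant along the vector field
\[
V_I=\partial_s+v_s(a_I)\,k\,\partial_k ,
\]
in the following sense.

\begin{lem}\label{transport}
On $\Omega'$ we have
\begin{align*}
|F_I^f|+\frac{\ell}{\ka|I|}\,|V_IF_I^f|&\lesssim n_I^*&&(I\in\cI_m),\\
|E_I^f|+\frac{\ell}{\ka|I|}\,|V_IE_I^f|&\lesssim R&&(I\in\cI_n,\ n<m).
\end{align*}
\end{lem}

\begin{proof}
For $\mu>0$ put $k'=\mu^{-1/2}$ and $z=(k-k')/\ell$, and define
\begin{gather*}
h_0(\mu)=\chi(k'/\ka)f(z),\qquad h_1(\mu)=\chi(k'/\ka)f'(z),\\
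h_2(\mu)=\chi(k'/\ka)\,zf'(z)+(k'/\ka)\,\chi'(k'/\ka)f(z).
\end{gather*}
Extend these functions by zero to $\mu\le0$. Then $F_I^f=\Tr h_0(T_I)$. This is a smooth function of $(s,k)$, because $T_I$ is a smooth family of compact operators and $h_0$ vanishes near $0$.

Let $T$ denote either $T_I$ or $T_{I'}\oplus T_{I''}$. In both cases $\partial_sT=-v_s(B)T-Tv_s(B)$, so
\[
\partial_s\Tr h_0(T)=-2\Tr\big(v_s(B)\,Th_0'(T)\big).
\]
A direct computation gives $-2\mu h_0'=k'\partial_{k'}h_0=-(k/\ell)h_1+h_2$ and $k\partial_kh_0=(k/\ell)h_1$. Therefore
\begin{equation}\label{Vtr}
V_I\Tr h_0(T)=\frac k\ell\Tr\big((v_s(a_I)-v_s(B))\,h_1(T)\big)+\Tr\big(v_s(B)\,h_2(T)\big).
\end{equation}
On $\ran\Pi_I$ we have $\|v_s(a_I)-v_s(B)\|\lesssim|I|$. We also have
\begin{equation}\label{room}
\ka|I|/\ell\ge\ka^2/4^m\ge1 .
\end{equation}
For $I\in\cI_m$, the trace norms of $h_i(T_I)$ are $O(n_I^*)$. This proves the first estimate.

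For the second estimate, by \eqref{Vtr} and \eqref{room}, it is enough to show that
\begin{equation}\label{trnorm}
\|h_i(T_I)-h_i(T_{I'}\oplus T_{I''})\|_1\lesssim R\qquad(i=0,1,2).
\end{equation}
Put $y=\ka^3(\mu-k^{-2})/\ell$. On the support of $h_i$ we have $dz/dy\asymp1$, the higher derivatives of $z$ with respect to $y$ are bounded, and $z=0$ corresponds to $y=0$. So, as a function of $y$, $h_i$ stays in a bounded subset of the Schwartz space. It is therefore a smooth function of $U=(y-\mathrm i)/(y+\mathrm i)$ on the unit circle, and
\[
h_i=\sum_{p\in\mathbb Z}c_pU^p,\qquad\sum_p|p|\,|c_p|\lesssim1 .
\]
Substitute the two operators for $\mu$. By Lemma \ref{basic}(b), the resulting unitaries $U_1$ and $U_2$ differ by an operator of rank at most $2R$. Hence $\|U_1^p-U_2^p\|_1\le|p|\,\|U_1-U_2\|_1\le4R|p|$, and \eqref{trnorm} follows.
\end{proof}

\subsection{Almost orthogonality}

\begin{lem}\label{orth}
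Let $n\le m$ and $\alpha=2^{1-n}$. For $I\in\cI_n$ let $\widetilde G_I$ be a real smooth function on $\Omega'$, and put $G_I=\ell\,\partial_k\widetilde G_I$. Suppose that both $G=G_I$ and $G=\widetilde G_I$ satisfy
\[
\|G\|_{L^2(\Omega')}+\frac\ell{\ka\alpha}\,\|V_IG\|_{L^2(\Omega')}\le A_I .
\]
Then
\[
\Big\|\sum_{I\in\cI_n}G_I\Big\|_{L^2(\Omega)}^2\lesssim(n+1)\sum_{I\in\cI_n}A_I^2 .
\]
\end{lem}

\begin{proof}
Let $\omega\ge0$ be a fixed smooth function of $(s,k/\ka)$ that equals $1$ on $\Omega$ and has compact support in the interior of $\Omega'$. Suppose that $I$ and $J$ are $q\ge2$ positions apart in $\cI_n$, so that $|a_I-a_J|\asymp q\alpha$. Then
\[
V_J-V_I=c(s)\,k\,\partial_k,\qquad c(s)=\frac{a_J-a_I}{2\beta_s(a_I)\beta_s(a_J)} .
\]
The function $\vartheta=\omega\ell/(ck)$ satisfies $|\vartheta|+|V_I\vartheta|\lesssim\ell/(\ka q\alpha)$. We have $\omega G_J=\vartheta\,(V_J-V_I)\widetilde G_J$. Integrating the term with $V_I$ by parts gives
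\[
\iint\omega\,G_IG_J=\iint\vartheta\,G_I\,V_J\widetilde G_J+\iint\Big(\vartheta\,V_IG_I+\big(V_I\vartheta+v_s(a_I)\vartheta\big)G_I\Big)\widetilde G_J .
\]
By the hypothesis and \eqref{room},
\[
\Big|\iint\omega\,G_IG_J\Big|\lesssim\frac\ell{\ka q\alpha}\Big(\frac{\ka\alpha}\ell+1\Big)A_IA_J\lesssim\frac{A_IA_J}q .
\]
For $q\le1$ the Cauchy--Schwarz inequality gives the bound $O(A_IA_J)$. Now sum over $I$ and $J$, using $2A_IA_J\le A_I^2+A_J^2$ and $\sum_{q\le2^n}1/q\lesssim n+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
On $\Omega$, the sum in the statement equals $F_{I_0}^\psi+O(1)$. Indeed, the terms affected by the cut-off $\chi$ have $|k-\sqrt{\la_j}|\gtrsim\ka$, so they are negligible by the decay of $\psi$ and the rough Weyl bound. By Lemma \ref{basic}(a), each of the $O(\ka^2)$ other terms changes by $O(\ka^{-9})$.

Write $\psi=\widetilde\psi'$ with $\widetilde\psi$ a Schwartz function. Then $F_I^\psi=\ell\,\partial_kF_I^{\widetilde\psi}$ and $E_I^\psi=\ell\,\partial_kE_I^{\widetilde\psi}$. So Lemmas \ref{transport} and \ref{orth} apply to each level in \eqref{tele}. At level $m$, \eqref{nstar} gives
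\[
\Big\|\sum_{I\in\cI_m}F_I^\psi\Big\|_{L^2(\Omega)}^2\lesssim(m+1)\,2^m\ka\log^5\ka .
\]
At level $n<m$ we have $A_I^2\lesssim R^2\ka$, and hence
\[
\Big\|\sum_{I\in\cI_n}E_I^\psi\Big\|_{L^2(\Omega)}^2\lesssim(n+1)\,2^n\ka R^2\lesssim2^n\ka\log^5\ka .
\]
The square roots of the last bounds form a geometric series in $n$. The triangle inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume that $\La$ is large. Choose $\ka=2^{m_0}$ with $\ka\le\sqrt\La<2\ka$. With $\Phi$ as in Lemma \ref{weyl}, put $\psi(x)=\Phi(x)-\Phi(x/2)$. This is an odd Schwartz function, so both $\psi$ and $\psi'$ have integral zero. Define
\begin{align*}
D_m(s,k)&=\sum_j\psi\Big(\frac{k-\sqrt{\la_j(s)}}{\ell_m}\Big)\qquad(0\le m<m_0),\\
D_{-1}(s,k)&=N_s(k^2)-\sum_j\Phi\Big(\frac{k-\sqrt{\la_j(s)}}{\ell_0}\Big).
\end{align*}
The sum of these functions telescopes. Since $\ell_{m_0}=1$, Lemma \ref{weyl} gives
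\begin{equation}\label{LP}
N_s(k^2)-W_s(k^2)=\sum_{m=-1}^{m_0-1}D_m(s,k)+O(1)\qquad\text{on }\Omega .
\end{equation}

For fixed $s$, let $\|\cdot\|$ be the norm of $L^2([\ka,3\ka],dk/\ka)$. Set
\[
b_{-1}(s)=\|D_{-1}\|,\qquad b_m(s)=2^{-m/2}\big(\|D_m\|+\ell_m\|\partial_kD_m\|\big)\quad(m\ge0).
\]
The function $\one_{[0,\infty)}-\Phi$ is bounded and decays rapidly. By Lemma \ref{basic}(a) it follows that $|D_{-1}|\lesssim1+n_{I_0}^*$ on $\Omega$. Using \eqref{nstar} for $m=-1$, and Proposition \ref{key} for $\psi$ and $\psi'$ otherwise, we obtain
\begin{equation}\label{bm}
\int_1^2b_m(s)^2\,ds\lesssim\log^6\ka\qquad(-1\le m<m_0).
\end{equation}

The substitution $\la=k^2$ in \eqref{LP} yields
\begin{equation}\label{th}
\Theta_s(\La)\lesssim1+\sum_{m=-1}^{m_0-1}2^{m/2}\,b_m(s).
\end{equation}

For the number variance, let $1\le L\le\sqrt\La$ and $k_L=\sqrt{k^2+L}$. The boundary term of $W_s$ changes by $O(1)$ between $k^2$ and $k_L^2$. For $k^2\in[\La,2\La]$ we have $\ka\le k\le k+L/\ka\le3\ka$, $0\le k_L-k\le L/\ka$ and $dk_L/dk\asymp1$. So the quadratic mean of $D_m(s,k_L)-D_m(s,k)$ over these $k$ is $O(\|D_m\|)$. For $m\ge0$ it is also $O\big((L/\ka)\|\partial_kD_m\|\big)$. Therefore
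\begin{equation}\label{si}
\Sigma_s(\La,L)\lesssim1+\sum_{m=-1}^{m_0-1}2^{m/2}\min(1,2^{-m}L)\,b_m(s).
\end{equation}
The coefficients of the $b_m$ add up to $O(\sqrt\ka)$ in \eqref{th} and to $O(\sqrt L)$ in \eqref{si}. Minkowski's inequality and \eqref{bm} now give \eqref{avg}.

For the almost everywhere statement, put $Z_{m_0}(s)=\sum_mb_m(s)^2$. By \eqref{bm},
\[
\sum_{m_0}m_0^{-9}\int_1^2Z_{m_0}(s)\,ds<\infty .
\]
So for almost every $s\in[1,2]$ we have $b_m(s)^2\le C_sm_0^9$ for all $m$ and all large $m_0$. Inserting this in \eqref{th} and \eqref{si} gives \eqref{ae}, simultaneously for all $\La$ and $L$. Finally $(Y_{2^n})_s=Y_{2^ns}$, so applying the result to the shapes $Y_{2^n}$, $n\in\mathbb Z$, covers almost every $s>0$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is Chebyshev's inequality on each dyadic interval.

For (2), observe that two eigenvalues at distance at most $1$ both lie in $(\la,\la+2]$ for a set of $\la$ of measure at least $1$. So the number of pairs is at most $\int_{-2}^\La(N_s(\la+2)-N_s(\la))^2d\la$. We bound this by summing \eqref{ae}, with $L=2$, over dyadic intervals.

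For (3), let $\nu_n$ be the number of eigenvalues in $[n,n+1)$. Then $\sum_{n\le\La}\nu_n\asymp\La$ by Weyl's law, and $\sum_{n\le\La}\nu_n^2=O(\La\log^9\La)$ by (2). Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{remk}
Theorem \ref{main} also holds for all the self-adjoint extensions studied in \cite{HK}. By Krein's formula their resolvents differ from the Friedrichs resolvent by an operator of bounded finite rank, so their counting functions differ from $N_s$ by $O(1)$.
\end{remk}

\subsection{On the L-shaped table}
An L-shaped table is described by two horizontal lengths and two vertical lengths. The stretch multiplies the first two by a common factor. By Fubini's theorem, \eqref{ae} therefore holds for Lebesgue almost every table $Y$.

For such a table, with the Dirichlet condition,
\[
N(\la)=\frac{|Y|}{4\pi}\,\la-\frac{|\partial Y|}{4\pi}\sqrt\la+O(\la^{1/4}\log^5\la)
\]
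outside a set of density zero. Moreover, an eigenvalue below $\La$ has on average $O(\log^9\La)$ others within distance $1$. The same statements hold for almost every barrier billiard.

\end{document}
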